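\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\title{The square-lattice Potts antiferromagnet with four or more colors does not order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $q$-state Potts antiferromagnet gives each site of $\Z^2$ one of $q$ colors and penalizes neighbors of equal color. At zero temperature it is the uniform proper $q$-coloring. We prove that for $q\ge4$ it has no long-range order at any temperature, zero included: every periodic Gibbs measure is invariant under permutations of the colors and has no infinite Kempe chain. The cases $q=4,5$ are new. The proof combines cluster flips, a comparison with independent percolation at parameter $1/2$ on a random planar graph, and a topological obstruction. As a consequence, no boundary condition can make a color more frequent than another on either sublattice.
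\end{abstract}

\maketitle

\section{Introduction}

A ferromagnet orders at low temperature because doing so lowers its energy. An antiferromagnet with many ground states may order for a different reason. Reserving some colors for one sublattice leaves more freedom on the other, and the resulting gain in entropy can break the color symmetry. Whether this happens depends delicately on the lattice and on the number $q$ of colors. Proper $q$-colorings of $\Z^d$ do order when $d$ is large compared to $q$~\cite{PS23}. In the plane, the three-state model orders on the diced lattice~\cite{KSS08}, and for every $q$ there are planar lattices on which the $q$-state model orders~\cite{H13}.

For the square lattice, the prediction is that $q=3$ is critical at zero temperature~\cite{Bax82} and that the model is disordered at all temperatures once $q\ge4$. It is strongly supported by simulations~\cite{FS99}; see also the lectures~\cite{PS20}. Rigorous progress has come from two sides. Proper $3$-colorings are described by a height function, which has been shown to delocalize~\cite{CPST21,DHLRR22}. For many colors, Dobrushin's criterion gives a unique Gibbs measure when $q>8$. At zero temperature this was improved to $q\ge7$ by Salas and Sokal~\cite{SS97} and to $q\ge6$ by Achlioptas, Molloy, Moore and Van Bussel~\cite{AMMV05}. Goldberg, Jalsenius, Martin and Paterson~\cite{GJMP06} then covered $q\ge6$ at all temperatures, as well as $q\le5$ above explicit positive temperatures. To our knowledge, it has remained open whether the model with four or five colors orders at low or zero temperature.

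\medskip
We show that it does not (Theorem~\ref{thm:main}). Our approach is geometric and involves no numerical estimate. Color symmetry can only be broken if some two-colored cluster, or \emph{Kempe chain}, is infinite, and we prove that all these clusters are finite.

We use a comparison with independent percolation, in the spirit of the work of Coupier, Henry, Jahnel and K\"oppl~\cite{CHJK24} on the planar two-neighbor graph. They reveal a dependent planar configuration so that each variable is conditionally open with probability at most $1/2$, except at certain exceptional places. Planarity, together with a local pattern that the model forbids, takes care of the exceptions, and what is left is compared with critical independent percolation. Bou-Rabee and Peres~\cite{BRP26} used the same mechanism for Eulerian walkers. Our argument for a Gibbs measure has a similar shape. The variables are now the cluster flips of Wang, Swendsen and Koteck\'y~\cite{WSK89}, and the exceptional places are sites whose color is not resampled. The independent model lives on a random planar graph, where it is controlled by a theorem of Glazman, Harel and Zelesko~\cite{GHZ25}.

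\medskip
Section~\ref{sec:setting} contains the definitions, the results, a discussion of their scope and an outline of the argument. In Section~\ref{sec:flips} we reduce the main theorems to two propositions, which are proved in Sections~\ref{sec:domination} and~\ref{sec:three}. Section~\ref{sec:bc} deals with arbitrary boundary conditions. Two elementary lemmas are proved in the Appendix.

\section{Setting, main results and discussion}\label{sec:setting}

\subsection{Setting}

A site $x\in\Z^2$ is \emph{even} or \emph{odd} according to the parity of $x_1+x_2$. We write $o$ for the origin and $\Lambda_n=\{-n,\dots,n\}^2$. Fix an integer $q$ and an inverse temperature $\beta\in[0,\infty]$. If $\beta<\infty$, every $\sigma\in\{1,\dots,q\}^{\Z^2}$ is called \emph{admissible}. If $\beta=\infty$, only the proper colorings are admissible, that is, those with $\sigma_x\ne\sigma_y$ for all neighbors $x,y$.

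Given a finite set $\Lambda$ and an admissible $\tau$, let $\mu_\Lambda^\tau$ be the probability measure on configurations equal to $\tau$ outside $\Lambda$ defined by
\[
\mu_\Lambda^\tau(\sigma)\ \propto\ \prod_{\{x,y\}\cap\Lambda\ne\emptyset}e^{-\beta\one\{\sigma_x=\sigma_y\}} .
\]
The product runs over nearest-neighbor edges, and for $\beta=\infty$ its factors are read as $\one\{\sigma_x\ne\sigma_y\}$. A \emph{Gibbs measure} is a probability measure $\mu$ on admissible configurations such that, for every finite $\Lambda$, the conditional law of $\sigma$ given its values outside $\Lambda$ is $\mu_\Lambda^\sigma$. It is \emph{periodic} if it is invariant under a finite-index group $L$ of translations. Passing to a subgroup, we always assume that $L$ consists of even vectors.

For distinct colors $a,b$, let $K_{ab}=K_{ab}(\sigma)$ be the subgraph of $\Z^2$ induced by
\[
\{x\text{ even}\colon\sigma_x=a\}\ \cup\ \{y\text{ odd}\colon\sigma_y=b\}.
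\]
Its connected components are called \emph{clusters}. For a proper coloring, the clusters of $K_{ab}$ and $K_{ba}$ are the Kempe chains with colors $a$ and $b$. We say that $K_{ab}$ \emph{percolates} if it has an infinite cluster with positive probability.

\subsection{Results}

Our main result excludes long-range order for every $q\ge4$.

\begin{theorem}[Absence of long-range order]\label{thm:main}
Let $q\ge4$ and $\beta\in[0,\infty]$. Every periodic Gibbs measure $\mu$ on $\Z^2$ is invariant under all permutations of the colors. Moreover, for any colors $a,b$, equal or not,
\[
\mu(\sigma_x=a,\ \sigma_y=b)\longrightarrow q^{-2}\qquad\text{as }|x-y|\to\infty .
\]
\end{theorem}

It is a consequence of the following percolation statement.

\begin{theorem}[Finite Kempe chains]\label{thm:kempe}
Let $q\ge4$ and $\beta\in[0,\infty]$. Under a periodic Gibbs measure, none of the graphs $K_{ab}$ percolates.
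\end{theorem}

Periodicity is not needed for the vanishing of the order parameter. Fix a color $a$, let $E_n$ be the set of even sites of $\Lambda_n$, and put
\[
F_n(\sigma)=\frac1{|E_n|}\sum_{x\in E_n}\Big(\one\{\sigma_x=a\}-\frac1q\Big).
\]

\begin{corr}[Arbitrary boundary conditions]\label{cor:bc}
Let $q\ge4$, $\beta\in[0,\infty]$ and $\varepsilon>0$. There is $c>0$ such that, for all large $n$,
\[
\sup_{\tau\text{ admissible}}\ \mu_{\Lambda_n}^\tau\big(|F_n|\ge\varepsilon\big)\le e^{-cn^2}.
\]
The same holds for the odd sites. In particular, under any Gibbs measure, each color almost surely has density $1/q$ on each sublattice.
\end{corr}

\subsection{Discussion}

\subsubsection{The number of colors}
The assumption $q\ge4$ cannot be weakened. For $q=3$, the proper coloring $\sigma_x=x_1+x_2\pmod 3$ admits no proper modification on a finite set; see~\cite{ABCMS21}. The Dirac mass at this coloring is therefore a periodic Gibbs measure at $\beta=\infty$. It is not color symmetric, and its Kempe chains are infinite staircases.

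\subsubsection{The lattice}
In view of~\cite{KSS08,H13}, no argument based on planarity alone can prove Theorem~\ref{thm:main}. We also use that every site has only four neighbors. This enters in Section~\ref{sec:domination}, and at zero temperature also in Lemma~\ref{lem:surgery}.

\subsubsection{What remains open}
Our method is qualitative. It gives no rate of decay, and it does not exclude that several color-symmetric Gibbs measures coexist. For $q=4,5$ we therefore do not obtain the following stronger part of the physical prediction.

\begin{conjecture}
For $q\in\{4,5\}$ and every $\beta\in[0,\infty]$, the Gibbs measure on $\Z^2$ is unique and its correlations decay exponentially.
\end{conjecture}

\subsection{Strategy of proof of Theorem~\ref{thm:kempe}}

Fix three colors $a,b,c$ and suppose that $K_{cb}$ does not percolate. By flipping finite $\{b,c\}$-clusters, we can decide with independent fair coins which odd sites have color $b$. We would like to conclude that $K_{ab}$ is no larger than a planar percolation with parameter $1/2$. The obstacle is formed by the even sites of color $a$. They are not affected by the flips and act as vertices that are always open.

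An always-open vertex with three neighbors is harmless, since it can be replaced by a triangle. One with four neighbors creates a crossing and destroys planarity. This last pattern can be forbidden. Indeed, an even site whose four neighbors all have color $b$ or $c$ can be recolored freely, and it takes color $a$ with probability $1/(q-2)\le1/2$. So it need not be treated as always open. We obtain independent site percolation with parameter $1/2$ on a planar graph, and deduce that $K_{ab}$ does not percolate either.

It follows that either all the $K_{ab}$ percolate or none does. In the first case, $K_{12}$, $K_{23}$ and $K_{31}$ would each contain a unique infinite cluster with one end. These three clusters would be disjoint, which is impossible in the plane.

In~\cite{CHJK24}, the variables are revealed by a depth-first search, and an enhancement argument is needed to obtain a strictly subcritical comparison. Here the flips replace the search, and the comparison at $1/2$ suffices.

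\section{From cluster flips to color symmetry}\label{sec:flips}

From now on, $q\ge4$ and $\mu$ is a periodic Gibbs measure.

\subsection{Resampling}

Fix distinct colors $b,c$ and let $S=\{x\colon\sigma_x\in\{b,c\}\}$. Given $\sigma$, each edge with one endpoint of color $b$ and the other of color $c$ is declared a \emph{link} with probability $1-e^{-\beta}$, independently of the others. We write $\PP$ for the joint law of $\sigma$ and the links.

A \emph{block} is a connected component of the graph with vertex set $S$ whose edges are the links. Each block is contained in a cluster of $K_{cb}$ or in a cluster of $K_{bc}$. In the first case, where its odd sites have color $b$ and its even sites have color $c$, we call the block \emph{open}. An even site is \emph{free} if it is not in $S$ while its four neighbors are. Let $\F$ be the $\sigma$-algebra generated by $S$, by the links, and by the colors of all sites that are neither free nor in a finite block.

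The next lemma is essentially the representation of~\cite{WSK89}. Its proof is in the Appendix.

\begin{lemma}[Resampling]\label{lem:resample}
Conditionally on $\F$, the states of the finite blocks and the colors of the free sites are all independent. Each finite block is open with probability $1/2$, and the color of each free site is uniform among the $q-2$ colors other than $b$ and $c$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

Assume Theorem~\ref{thm:kempe}, so that all blocks are finite. Exchanging $b$ and $c$ everywhere then amounts to reversing the state of every block. By Lemma~\ref{lem:resample}, this preserves $\mu$. Transpositions generate all permutations, so $\mu$ is color symmetric. In particular, $\mu(\sigma_x=b)=1/q$ for all $x$ and $b$.

If $x,y\in S$ lie in different blocks, their colors are conditionally independent and uniform on $\{b,c\}$. Hence
\[
\big|\mu(\sigma_x=b,\sigma_y=b)-\mu(\sigma_x=b,\sigma_y=c)\big|\le\PP(x\text{ and }y\text{ lie in the same block}).
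\]
The right-hand side tends to $0$ as $|x-y|\to\infty$, by periodicity and because blocks are finite. This holds for every $c\ne b$. The $q$ numbers $\mu(\sigma_x=b,\sigma_y=c)$, $1\le c\le q$, have sum $1/q$, so each of them tends to $q^{-2}$. \qed

\subsection{Proof of Theorem~\ref{thm:kempe}}

We need two ingredients.

\begin{prop}[Propagation]\label{prop:propagation}
Let $a,b,c$ be distinct colors. If $K_{cb}$ does not percolate, then $K_{ab}$ does not percolate.
\end{prop}

\begin{prop}[One pair does not percolate]\label{prop:three}
If $\mu$ is ergodic under $L$, then at least one of $K_{12}$, $K_{23}$ and $K_{31}$ does not percolate.
\end{prop}

The $L$-ergodic components of $\mu$ are Gibbs measures~\cite[Chapter~14]{Geo11}, so we may assume that $\mu$ is ergodic. Call a pair $(a,b)$ of distinct colors \emph{good} if $K_{ab}$ does not percolate. Proposition~\ref{prop:three} provides a good pair $(c,b)$.

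By Proposition~\ref{prop:propagation}, a good pair stays good when its first color is changed. Translating $\mu$ by $(1,0)$ gives another periodic Gibbs measure and exchanges the two parities. Hence a good pair also stays good when its second color is changed. Given any pair $(a',b')$ of distinct colors, choose $a\notin\{b,b'\}$. Then $(a,b)$, $(a,b')$ and $(a',b')$ are good in turn. \qed

\section{Domination by a planar percolation at one half}\label{sec:domination}

In this section we prove Proposition~\ref{prop:propagation}. A connected graph has \emph{at least $k$ ends} if the removal of some finite set of vertices leaves at least $k$ infinite components. We use two known results. The first is the counting part of the Burton--Keane argument, which requires no finite-energy assumption; see~\cite{BK89} and~\cite[Chapter~7]{LP16}.

\begin{theorem}[Burton--Keane]\label{thm:BK}
If the law of a random subgraph of $\Z^2$ is invariant under a finite-index group of translations, then almost surely none of its components has at least three ends.
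\end{theorem}

\begin{theorem}[Glazman--Harel--Zelesko~\cite{GHZ25}]\label{thm:GHZ}
Consider independent site percolation with parameter $p\le1/2$ on an infinite, connected, locally finite planar graph. Almost surely, the number of infinite open clusters is either zero or infinite.
\end{theorem}

The way in which we combine these theorems in Step~3 below follows the treatment of the loop $O(n)$ model in~\cite{GHZ25}.

\begin{proof}[Proof of Proposition~\ref{prop:propagation}]
We use the notation of Section~\ref{sec:flips} for the colors $b,c$.

\medskip\noindent
\textbf{Step 1: A planar graph.} Call an even site \emph{pinned} if it has color $a$ and is not free. The set of pinned sites is $\F$-measurable. Since $a\notin\{b,c\}$, a pinned site is not in $S$. As it is not free,
\begin{equation}\label{eq:pattern}
\text{a pinned site has at most three neighbors in }S.
\end{equation}

Let $G$ be the following $\F$-measurable subgraph of $\Z^2$. Its vertices are the sites of finite blocks, the free sites and the pinned sites. Its edges are the links of finite blocks, together with all edges of $\Z^2$ that join a free or pinned site to a site of a finite block.

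We transform $G$ in two stages. First, we delete each pinned site and join its neighbors in $G$ pairwise. By~\eqref{eq:pattern}, this replaces a star with at most three leaves by a triangle, an edge or nothing. The new edges can be drawn alongside the star. Pinned sites are even, hence pairwise non-adjacent, so all these replacements can be made simultaneously without creating a crossing. Second, we contract each finite block to a single vertex and discard loops and repeated edges.

The result is an $\F$-measurable, locally finite planar graph $H$, not necessarily connected. Its vertices are the finite blocks and the free sites.

\medskip\noindent
\textbf{Step 2: An independent percolation on $H$.} Open blocks have already been defined. We declare a free site open if it has color $a$. If it has another color, we declare it open with probability $(q-4)/(2(q-3))$, using additional independent randomness. By Lemma~\ref{lem:resample}, a free site is then open with conditional probability
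\[
\frac1{q-2}+\frac{q-3}{q-2}\cdot\frac{q-4}{2(q-3)}=\frac12 .
\]
Thus, conditionally on $\F$, the open vertices form an independent site percolation with parameter $1/2$ on $H$.

Let $\xi$ be the subgraph of $G$ induced by the sites of open finite blocks, the open free sites and all pinned sites. The law of $\xi$ is $L$-invariant. By construction, two open vertices of $H$ lie in the same open cluster of $H$ if and only if the corresponding sites are connected in $\xi$. Since the contracted blocks are finite, the infinite open clusters of $H$ correspond bijectively to the infinite components of $\xi$.

We claim that almost surely
\begin{equation}\label{eq:inclusion}
K_{ab}\subset\xi .
\end{equation}
An odd site of color $b$ lies in an open block. This block is contained in a cluster of $K_{cb}$, and so it is finite by hypothesis. An even site of color $a$ is either pinned, or free and open. Every edge between two such sites belongs to $G$, which proves~\eqref{eq:inclusion}.

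\medskip\noindent
\textbf{Step 3: Conclusion.} Suppose that $\xi$ has an infinite component with positive probability. Condition on $\F$, and consider a realization for which this event has positive conditional probability. Then some connected component $H_0$ of $H$ contains an infinite open cluster with positive conditional probability, and in that case it contains infinitely many by Theorem~\ref{thm:GHZ}. Hence there is a finite connected set $W$ of vertices of $H_0$ that meets at least three infinite open clusters with positive conditional probability.

On this event, declare all vertices of $W$ open. This adds finitely many sites to $\xi$ and joins three of its infinite components, so the new graph has a component with at least three ends. Since the states of the vertices of $H$ are independent fair coins, the modified configurations also have positive conditional probability. Integrating over $\F$, we contradict Theorem~\ref{thm:BK}.

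Therefore all components of $\xi$ are almost surely finite, and by~\eqref{eq:inclusion} the same is true of $K_{ab}$.
\end{proof}

\section{Three disjoint color pairs cannot percolate}\label{sec:three}

In this section $\mu$ is ergodic under $L$. We first determine the shape of a possible infinite cluster, and then prove Proposition~\ref{prop:three}.

\subsection{Uniqueness and one end}

The Gibbs property yields the following principle. Let $\Lambda$ be finite, and suppose that every configuration in an event $A$ can be changed inside $\Lambda$ into an admissible configuration in an event $A'$. Then $\mu(A)>0$ implies $\mu(A')>0$.

At zero temperature the colors of single sites cannot be changed at will, so we need a specific modification. Write
\[
D_n=\{x\colon|x_1|+|x_2|\le n\}\qquad\text{and}\qquad C_n=D_n\setminus D_{n-1}.
\]
The proof of the next lemma is in the Appendix.

\begin{lemma}[Local modification]\label{lem:surgery}
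Let $n\ge6$ be even and $a\ne b$. For every admissible $\sigma$ there is an admissible $\sigma'$, equal to $\sigma$ outside $D_n$, with the following properties.
\begin{enumerate}[(i)]
\item The sites of $K_{ab}(\sigma)$ on $C_n$ all belong to a single cluster of $K_{ab}(\sigma')$.
\item Two sites outside $D_n$ that are connected in $K_{ba}(\sigma')$ are also connected in $K_{ba}(\sigma)\setminus D_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Shape of an infinite cluster]\label{lem:shape}
If $K_{ab}$ percolates, then almost surely it has exactly one infinite cluster, and this cluster has exactly one end.
\end{lemma}

\begin{proof}
By ergodicity, the number $N\ge1$ of infinite clusters of $K_{ab}$ is almost surely constant. Suppose that $N\ge2$. Choose an even $n\ge6$ such that $D_n$ meets at least $\min(N,3)$ infinite clusters with positive probability, and apply Lemma~\ref{lem:surgery} on this event. By~(i), all infinite components of $K_{ab}(\sigma)\setminus D_n$ that belong to clusters meeting $D_n$ lie in one cluster of $K_{ab}(\sigma')$. If $N=2$, then $K_{ab}(\sigma')$ has exactly one infinite cluster, which contradicts the definition of $N$. If $N\ge3$, then it has a cluster with at least three ends, which contradicts Theorem~\ref{thm:BK}. Hence $N=1$.

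Suppose next that the infinite cluster has at least two ends with positive probability. Then, for some even $n\ge6$, the graph $K_{ab}\setminus D_{n-1}$ has two infinite components with positive probability. Apply Lemma~\ref{lem:surgery} with $a$ and $b$ exchanged. Each of these two components contains an infinite path outside $D_n$, and by~(ii) the two paths lie in different clusters of $K_{ab}(\sigma')$. This contradicts $N=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:three}}

Planar restrictions on the coexistence of stationary clusters go back to~\cite{BK91}. Two disjoint infinite clusters may well coexist, even under finite energy~\cite{HM09}, which is why we use three.

Suppose that $K_{12}$, $K_{23}$ and $K_{31}$ all percolate, and let $X_1,X_2,X_3$ be their infinite clusters. They have pairwise disjoint vertex sets, and by Lemma~\ref{lem:shape} each has one end. We will find a $K_{3,3}$ minor in $\Z^2$.

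Choose $r$ such that $B=\Lambda_r$ meets all three clusters with probability at least $3/4$. For a finite set $D$, let $D^+$ be the union of $D$ and of all finite components of the graphs $X_i\setminus D$, $i=1,2,3$. Each $X_i$ is connected and locally finite, so $D^+$ is finite. For $z\in L$, put $B'=B+z$. By $L$-invariance,
\[
\mu\big(B^+\cap B'\ne\emptyset\big)+\mu\big((B')^+\cap B\ne\emptyset\big)
=\mu\big(B^+\cap(B+z)\ne\emptyset\big)+\mu\big(B^+\cap(B-z)\ne\emptyset\big),
\]
and this tends to $0$ as $|z|\to\infty$. We may therefore fix $z$ and a configuration in which both $B$ and $B'$ meet all three clusters, and
\[
B^+\cap B'=\emptyset=(B')^+\cap B .
\]

Since $X_i$ has one end, $X_i\setminus(B\cup B')$ has a unique infinite component $Y_i$. A site of $X_i$ in $B$ is not in $(B')^+$, so it is the start of an infinite self-avoiding path in $X_i\setminus B'$. After its last visit to $B$, this path runs in $Y_i$. Hence $Y_i$ is adjacent to $B$. By the same argument, it is adjacent to $B'$.

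Choose a path in $Y_i$ from a neighbor of $B$ to a neighbor of $B'$. Take $M$ so large that $\Lambda_{M-1}$ contains $B$, $B'$ and these three paths. Let $Z_i$ be the component of $Y_i\cap\Lambda_{M-1}$ that contains the $i$-th path. Since $Y_i$ is infinite and connected, $Z_i$ is adjacent to the ring $R=\Lambda_M\setminus\Lambda_{M-1}$.

The six sets $Z_1,Z_2,Z_3,B,B',R$ are connected and pairwise disjoint, and each of the first three is adjacent to each of the last three. This contradicts the planarity of $\Z^2$. \qed

\section{Proof of Corollary~\ref{cor:bc}}\label{sec:bc}

We treat the even sites; the argument for the odd sites is identical. Write $\theta_z\sigma=\sigma_{\cdot+z}$ and
\[
\delta_n=\sup_{\tau\text{ admissible}}\int|F_n|\,d\mu_{\Lambda_n}^\tau .
\]

\noindent
\textbf{Step 1: $\delta_n$ tends to $0$.} Let $\delta=\limsup_n\delta_n$, and choose boundary conditions $\tau_n$ that realize $\delta$ along a subsequence. Let $\nu_n$ be the law of $\theta_z\sigma$, where $\sigma$ has law $\mu_{\Lambda_n}^{\tau_n}$ and $z$ is independent and uniform in $E_n$. Along a further subsequence, $\nu_n$ converges weakly to a measure $\mu$ that is invariant under even translations. A fixed finite set, translated by $z$, lies in $\Lambda_n$ with probability tending to $1$. Since the interaction has finite range, $\mu$ is a Gibbs measure.

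For fixed $m$ we have, uniformly in $\sigma$,
\[
\Big|F_n-\frac1{|E_n|}\sum_{z\in E_n}F_m\circ\theta_z\Big|=O(m/n).
\]
Consequently $\delta\le\int|F_m|\,d\mu$ for every $m$. By Theorem~\ref{thm:main}, $\int F_m^2\,d\mu\to0$ as $m\to\infty$. Thus $\delta=0$.

\medskip\noindent
\textbf{Step 2: Concentration.} Consider those boxes $z+\Lambda_m$, $z\in(2m+2)\Z^2$, that are contained in $\Lambda_n$, and let $J$ be their number. Fix $m$ so large that $\delta_m\le\varepsilon/3$ and that, for all large $n$, these boxes cover all but a fraction $\varepsilon/3$ of $E_n$. Then
\[
|F_n|\le\frac\varepsilon3+\frac1J\sum_z|F_m\circ\theta_z| .
\]
No two of the boxes are adjacent. Given the colors outside them, the $J$ summands are therefore independent, with values in $[0,1]$ and means at most $\delta_m$. Hoeffding's inequality gives
\[
\mu_{\Lambda_n}^\tau(|F_n|\ge\varepsilon)\le e^{-2J\varepsilon^2/9},
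\]
and $J$ is of order $n^2$. The last assertion of the corollary follows from the Gibbs property and the Borel--Cantelli lemma. \qed

\section*{Appendix}

It remains to prove Lemmas~\ref{lem:resample} and~\ref{lem:surgery}.

\begin{proof}[Proof of Lemma~\ref{lem:resample}]
Let $\Lambda$ be finite. Condition on the colors outside $\Lambda$ and on the links among the edges that do not meet $\Lambda$. The remaining variables then have a law proportional to a product over the edges $\{x,y\}$ meeting $\Lambda$, with the following factors:
\begin{itemize}
\item $(1-e^{-\beta})\one\{\{\sigma_x,\sigma_y\}=\{b,c\}\}$ if the edge is a link;
\item $e^{-\beta}$ if it is not a link and both endpoints are in $S$;
\item $e^{-\beta\one\{\sigma_x=\sigma_y\}}$ in all other cases.
\end{itemize}

For a finite set $C$, let $T_C$ exchange $b$ and $c$ on $C$ if $C$ is a block, and do nothing otherwise. For an even site $x$ and a permutation $\pi$ of the colors fixing $b$ and $c$, let $T_{x,\pi}$ apply $\pi$ to $\sigma_x$ if $x$ is free, and do nothing otherwise. These maps are bijections, they change finitely many colors, and they leave each of the factors above unchanged. Hence they preserve $\PP$. They also fix all the variables that generate $\F$.

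There are countably many such maps, so almost surely the conditional law given $\F$ is invariant under all of them. Each map acts on a single coordinate, namely the state of one finite block or the color of one free site, and on each coordinate the maps act transitively. The only law with this invariance is the product of the uniform laws.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surgery}]
If $\beta<\infty$, give color $a$ to all even sites of $D_n$ and color $b$ to all its odd sites. Then $D_n$ is contained in $K_{ab}(\sigma')$ and disjoint from $K_{ba}(\sigma')$, so~(i) and~(ii) hold.

Let now $\beta=\infty$. All sites of $C_n$ are even. Call a coordinate direction $e\in\{\pm(1,0),\pm(0,1)\}$ \emph{bad} if $\sigma_{ne}=b$. In that case, call the odd site $u_e=(n-1)e$ and the even site $w_e=(n-2)e$ \emph{exceptional}. We define $\sigma'$ on $D_n$ in three stages; the choices are possible because $q\ge4$.
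\begin{enumerate}
\item A site of $C_n$ that has color $b$ and is not on an axis has two neighbors outside $D_n$. We give it a color different from $b$ and from the colors of these two neighbors. All other sites of $C_n$ keep their color.
\item If $e$ is bad, then $u_e$ has three neighbors on $C_n$, one of which is $ne$. We give $u_e$ a color different from their new colors, hence different from $b$. We then give $w_e$ a color different from $b$ and from $\sigma'_{u_e}$.
\item Every other site of $D_{n-1}$ receives color $a$ if it is even and color $b$ if it is odd.
\end{enumerate}

The edges leaving $D_n$ are properly colored by the first stage. Every edge inside $D_n$ has an odd endpoint in $D_{n-1}$. If this endpoint is some $u_e$, the edge is properly colored by the second stage. Otherwise the endpoint has color $b$. The only even sites of $D_n$ with color $b$ are the sites $ne$ with $e$ bad, and the only neighbor of such a site in $D_n$ is $u_e$. So $\sigma'$ is proper.

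To prove~(i), note that the non-exceptional sites of $D_{n-1}$ belong to $K_{ab}(\sigma')$, and that they form a connected set. Indeed, such a site off the axes can be joined to $D_2$ without touching the axes, and such a site on an axis can be joined to $o$ along that axis. A site of $C_n$ with color $a$ in $\sigma$ keeps its color. It has a non-exceptional neighbor in $D_{n-1}$: either it is $ne$ for a direction $e$ that is not bad, or it is off the axes and has an inner neighbor off the axes. This gives~(i).

To prove~(ii), observe that a site of $K_{ba}(\sigma')$ in $D_n$ is either $ne$ or $u_e$ for some bad $e$. The site $u_e$ has only one neighbor of color $b$, so it cannot be an interior vertex of a self-avoiding path in $K_{ba}(\sigma')$. Hence such a path between two sites outside $D_n$ avoids $D_{n-1}$ and uses only sites whose color has not been changed. It is therefore a path in $K_{ba}(\sigma)\setminus D_{n-1}$.
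\end{proof}

\end{document}
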